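\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathbf G}
\newcommand{\TT}{\mathbf T}
\newcommand{\HH}{\mathscr H}
\newcommand{\AAA}{\mathscr A}
\newcommand{\VV}{\mathscr V}
\newcommand{\WW}{\mathscr W}
\newcommand{\XX}{\mathcal X}
\newcommand{\UU}{\mathfrak U}
\newcommand{\gH}{\widetilde{\mathbb T}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
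\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\setcounter{tocdepth}{1}
\title{Reciprocity for derived Hecke operators at every good prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Venkatesh matched the action of a dual Selmer group on the cohomology of an arithmetic group with certain derived Hecke operators: those of degree one, at Taylor--Wiles primes of sufficiently high level. We prove a reciprocity law that holds at every good prime, in every degree and modulo every power of $p$. Congruences and torsion are allowed. Like Venkatesh's, our results assume the existence of Galois representations satisfying local--global compatibility.

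From this we determine the full global derived Hecke algebra, integrally at minimal level and rationally at any level. At minimal level, the integral cohomology is generated in its lowest degree if and only if the usual Hecke algebra is a flat complete intersection.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be a split reductive group over a number field $F$, let $Y$ be an arithmetic manifold attached to $\G$, and fix a prime $p$. For each good place $v$, Venkatesh \cite{V} studies a graded algebra $\HH_v(\Z/p^n)$, the local derived Hecke algebra, acting on $H^*(Y,\Z/p^n)$. Limits of these operators form the global derived Hecke algebra $\gH$. In degree zero the action can be read off from a Galois representation, since Hecke eigenvalues are traces of Frobenius. We aim at an equally precise description in all degrees.

\subsection{The reciprocity law}
Take $F=\Q$ and $\G$ simply connected, and localize at a maximal ideal $\fm$ of the usual Hecke algebra $\mathbb T$. Venkatesh assumes that Galois representations exist, that the residual image is big, that the level is minimal, that the cohomology is torsion-free and lies in the tempered range of degrees, and that $\mathbb T_\fm=\Z_p$. Let $\mathsf V$ be the $\Z_p$-dual of $H^1_f(\Z[1/S],\Ad^*\rho(1))$. He attaches to a degree one operator $T_{q,\nu,\alpha}$ a class $[q,\nu,\alpha]\in\mathsf V/p^n$. His main result \cite[Theorem 8.5, Lemma 8.29]{V} gives an action of $\mathsf V$ on cohomology for which the operator and the class agree modulo $p^n$, provided that
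\begin{itemize}
\item[(a)] $q\equiv1$ modulo $p^{a(n)}$, where the function $a$ comes from a compactness argument;
\item[(b)] $\overline\rho(\Frob_q)$ is conjugate to a strongly regular element of the split torus.
\end{itemize}
He asks in \cite[\S1.5]{V} whether both conditions can be dropped. The first is inherited by the derived local--global compatibility of Feng \cite{Feng}, who also expects it to be superfluous.

We remove both. Let $R$ be the deformation ring of $\overline\rho$, and let $\VV$ be the Pontryagin dual of the dual Selmer group of the universal deformation. In Venkatesh's setting $R=\Z_p$ and $\VV=\mathsf V$. To every local derived Hecke operator $\tau$ of degree $j$ with coefficients modulo $p^n$ we attach, by an explicit formula, a \emph{symbol} $\sigma(\tau)\in\wedge_R^j\VV/p^n$ (\S\ref{symbol}). It extends $[q,\nu,\alpha]$. Theorem \ref{main} says, at minimal level and with no restriction on congruences or torsion:
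\begin{quote}
\emph{There is a unique action of $\wedge^*_R\VV$ on the cohomology localized at $\fm$ such that, for every $n$ and every good place $v$, each $\tau\in\HH_v(\Z/p^n)$ acts as $\sigma(\tau)$.}
\end{quote}
For example, if $q_v\not\equiv1$ modulo $p$, then all operators of positive degree at $v$ act by zero, although $\HH_v$ need not vanish in positive degree.

\subsection{The global derived Hecke algebra}
A law for all operators bounds $\gH$ from above as well as from below. This has two consequences.

Theorem \ref{integral} shows that at minimal level $\gH$ acts precisely through $\wedge^*_R\VV$. In particular its image is graded commutative, without the multiplicity one hypothesis of \cite[Proposition 8.6]{V}. The theorem also finds the exact range of validity of \cite[Theorem 7.6]{V}: the integral cohomology is generated over $\gH$ in its lowest degree \emph{if and only if} $\mathbb T_\fm$ is a flat complete intersection.

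Theorem \ref{rational} concerns a tempered cuspidal eigensystem in characteristic zero. It needs neither minimality nor any vanishing of cohomology modulo $p$. It shows that $\gH\otimes\Q$ acts on the eigenspace precisely through the exterior algebra on the dual of the dual Selmer group, that the action is free, and that the reciprocity law holds in the limit along arbitrary sequences of good primes. This is the structure predicted in \cite[\S1.3]{V}.

\subsection{Making Frobenius generic}
The proof in \cite{V} places $q$ inside a Taylor--Wiles set, and this forces (a) and (b). We keep $v$ outside the Taylor--Wiles sets. The operators at $v$ then survive patching, and give classes in an $\Ext$-algebra of the patched module. We patch over a ring containing some Hecke operators as well as the diamond operators, so that this $\Ext$-algebra is free over the patched deformation ring $\sR$, even in the presence of congruences.

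The Taylor--Wiles sets can be chosen so that $\Frob_v$ is generic over $\sR/p$, even if $\overline\rho(\Frob_v)=1$. An identity in the $\Ext$-algebra may therefore be checked where $\Frob_v$ is strongly regular. There the local algebra has simple generators, and a generator of degree one is an extension class which can be computed from the action of inertia at $v$.

We use the patching method of Calegari--Geraghty \cite{CG} and Khare--Thorne \cite{KT}, with ultrafilters as in Scholze \cite{Sch}. Localizing a patched complex at a point of characteristic zero, to avoid vanishing conjectures, is done in \cite{KT,ACC,AC}. The idea of controlling an unbounded family at Iwahori level by means of a discriminant is due to Pan \cite{Pan} and Newton--Thorne \cite{NT}.

\subsection{Further discussion and problems}
There is a parallel, degree-lowering action of the derived deformation ring of Galatius--Venkatesh \cite{GV}. Congruences are allowed there by Cai \cite{Cai} and Tilouine--Urban \cite{TU}. Molin \cite{Molin} constructs a free action in characteristic zero for $\mathrm{GL}_n$ over CM fields, which a priori depends on choices. Other actions come from eigenvarieties \cite{HT} and from derived Hecke operators at $p$ \cite{KR}, and Sahu \cite{Sahu} extends Venkatesh's results on the trivial eigensystem. To our knowledge, (a) and (b) have not been removed before.

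Our theorems are conditional on the assumptions of \S\ref{assumptions}. In one respect we assume more than \cite{V}: local--global compatibility is imposed not only at Taylor--Wiles primes, but also, up to semisimplification, at the other good places with $q_v\equiv1$ modulo $p$. For Theorems \ref{main} and \ref{integral} this additional compatibility is needed only modulo a nilpotent ideal (Proposition \ref{nilpotent}). That is the form in which it has been proved for $\mathrm{GL}_n$ over CM fields, under splitting conditions on the places \cite[Theorem 3.1.1]{ACC}, \cite{Hev}. We do not treat operators at bad places, and we prove nothing about the rationality conjecture \cite[Conjecture 8.8]{V}.

\subsection{Notation}
Fix a split model of $\G$ over $\OO_F$, a Borel subgroup, and in it a split maximal torus $\TT$ of rank $r$, with cocharacter group $X_*$ and Weyl group $W$. To avoid square roots, we suppose given a character $\vartheta$ of $\TT$ that pairs to $1$ with each simple coroot. One exists if $\G$ is simply connected or $\G=\mathrm{GL}_n$. We assume that $p$ is odd and prime to $|W|$.

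Let $E/\Q_p$ be finite, with integers $\OO$, uniformizer $\varpi$ and residue field $k$. Put $\Lambda_n=\OO/p^n$ and $\Lambda_\infty=\OO$. The dual group $G^\vee$ and its torus $T^\vee$ are taken over $\OO$, with Lie algebras $\fg$ and $\ft=\Hom(X_*,\OO)$. Put
\[
A=\OO[X_*]=\OO[T^\vee],\qquad Z=A^W=\OO[G^\vee]^{G^\vee}.
\]

Let $K=\prod K_v$ be a level, and $S$ a finite set of finite places, containing those above $p$, outside which $K_v=\G(\OO_v)$. Finite places outside $S$ are \emph{good}. We assume that no group $\G(F)\cap gKg^{-1}$ has an element of order $p$. The manifold (or orbifold) $Y=Y(K)$ and the integer $\delta$ are as in \cite[\S1.8]{V}, except that we first divide $\G(F\otimes\mathbf R)$ by the identity component of the real points of its maximal $\Q$-split central torus. Define $q_0$ by $2q_0+\delta=\dim Y$. Derivations are continuous and $\OO$-linear, and $\varepsilon^2=0$. We suppress universal signs in identifying $\Ext^1$ with extensions, since they are absorbed by the automorphism $-1$ of $\VV$.

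\section{The local derived Hecke algebra}

In this section we find generators for $\HH_v$ after inverting a discriminant, and we regard derived Hecke operators as functions on $G^\vee$. Fix a good place $v$, with uniformizer $\varpi_v$ and residue field $k_v$ of size $q$. Put $G_v=\G(F_v)$, and let $p^m$ be the exact power of $p$ dividing $q-1$.

\subsection{Recollections}\label{recollections}
For an $\OO$-module $\Lambda$ put
\[
\HH_v^j(\Lambda)=\Ext^j_{G_v}(\OO[G_v/K_v],\Lambda[G_v/K_v])=\bigoplus_{\lambda\text{ dominant}}H^j(K_\lambda,\Lambda).
\]
Here $\Ext$ is taken in smooth representations, and $K_\lambda=K_v\cap\lambda(\varpi_v)K_v\lambda(\varpi_v)^{-1}$. For $\Lambda=\Lambda_n$ this is the derived Hecke algebra \cite[\S2.4]{V}. If $\lambda$ is strictly dominant, $K_\lambda$ is an extension of $\TT(k_v)$ by a group of pro-order prime to $p$, so $h\in H^*(\TT(k_v),\Lambda)$ defines an operator $T_{\lambda,h}$. Restriction to the torus is a map, natural in $\Lambda$,
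\begin{equation}\label{satake}
\HH_v(\Lambda)\to\bigl(A\otimes H^*(\TT(k_v),\Lambda)\bigr)^W,\qquad T_{\lambda,h}\mapsto\sum_{w\in W}w\lambda\otimes wh.
\end{equation}
By \cite[Theorem 3.3]{V} it is an isomorphism of algebras when $\Lambda=\Lambda_n$ with $n\le m$. In degree zero it is then the usual Satake isomorphism.

Fix a generator $\zeta_v$ of $k_v^\times$. Pullback along $X_*\to\TT(k_v)$, $\lambda\mapsto\lambda(\zeta_v)$, maps $H^j(\TT(k_v),\Lambda)$ to $H^j(X_*,\Lambda)=\wedge^j\ft\otimes\Lambda$. Thus $\tau\in\HH^j_v(\Lambda)$ gives an element
\[
f_\tau\in\Omega^j\otimes\Lambda,\qquad\text{where }\Omega^*=(A\otimes\wedge^*\ft)^W.
\]
If $n\le m$ then $H^*(\TT(k_v),\Lambda_n)=\wedge^*\ft\otimes\mathrm{Sym}^*\ft\otimes\Lambda_n$. The polynomial generators have degree two and lift to $H^2(\TT(k_v),\OO)$. Hence
\[
\HH_v(\Lambda_n)=\AAA\otimes\Lambda_n,\qquad\text{where }\AAA=(A\otimes\wedge^*\ft\otimes\mathrm{Sym}^*\ft)^W,
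\]
and $\tau\mapsto f_\tau$ is the algebra map killing the polynomial generators.

Choose a regular $\lambda_0\in X_*$ and put $d=\prod_\alpha(e^\alpha-1)\prod_{w\ne w'}(e^{w\lambda_0}-e^{w'\lambda_0})\in Z$, where $\alpha$ runs over the roots of $G^\vee$. Then $d$ is nonzero modulo $\varpi$, and $Z[1/d]\to A[1/d]$ is a Galois covering with group $W$. A point of $T^\vee$ at which $d$ is invertible has centralizer $T^\vee$. It is conjugate, \'etale locally, to any point of $G^\vee$ at which $Z$ takes the same values.

\begin{lemma}\label{generators}
Let $j>0$.
\begin{itemize}
\item[(a)] If $m=0$, $\tau\in\HH_v^j(\Lambda_n)$ and $\lambda$ is strictly dominant, then $\tau T_{\lambda,1}=0$.
\item[(b)] If $m>0$, then $p^m$ kills $\HH^j_v(\OO)$ and $\HH_v^j(\Lambda_n)$. If moreover $m<n<\infty$, each $\tau\in\HH^j_v(\Lambda_n)$ equals $\tau_0+p^{n-m}\tau_1$, where $\tau_0$ lifts to $\HH^j_v(\OO)$ and $\tau_1\in\HH^j_v(\Lambda_m)$.
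\item[(c)] The $Z[1/d]$-algebra $\AAA[1/d]$ is generated by the elements $T_{\lambda,h}=\sum_ww\lambda\otimes wh$, with $\lambda$ strictly dominant and $h$ in $\wedge^1\ft$ or in $\mathrm{Sym}^1\ft$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The operator $T_{\lambda,1}$ factors through $\Lambda_n[G_v/K_\lambda]$. This is projective, since $K_\lambda$ has pro-order prime to $p$.

(b) As $p\nmid|W|$, every $K_\lambda$ has Sylow $p$-subgroup $(\Z/p^m)^r$, whose cohomology in positive degree is killed by $p^m$. The Bockstein of $\tau$ in $\HH^{j+1}_v(\OO)$ is therefore the Bockstein of some $\tau_1\in\HH_v^j(\Lambda_m)$, and then $\tau-p^{n-m}\tau_1$ lifts.

(c) By Galois descent, $\AAA[1/d]$ is generated by $(A\otimes\wedge^1\ft)^W$ and $(A\otimes\mathrm{Sym}^1\ft)^W$. So it is enough to see that the strictly dominant cocharacters span $A$ over $Z$. Let $\lambda$ be one of them. The polynomial $\prod_w(x-e^{w\lambda})$ has coefficients in $Z$ and invertible constant term, so $1\in e^{N\lambda}Z[e^\lambda]$ for all $N$. Multiply by a given element of $X_*$ and take $N$ large.
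\end{proof}

\subsection{Gradients}
Let $\widetilde G\to G^\vee$ be the product of the connected centre and the simply connected cover of the derived group, and let $\widetilde T$ be the preimage of $T^\vee$. Because $p\nmid|W|$, this covering is \'etale and $\fg$ has a perfect invariant symmetric form, which we fix. Let $\psi_1,\dots,\psi_r$ be the fundamental characters together with a basis of characters of the central factor. Define $\nabla\psi_a:\widetilde G\to\fg$ by
\[
\psi_a\bigl(g(1+\varepsilon X)\bigr)=\psi_a(g)+\varepsilon\langle\nabla\psi_a(g),X\rangle.
\]
This map is equivariant for conjugation, so $\nabla\psi_a(g)$ is fixed by $g$, and it carries $\widetilde T$ to $\ft$. For $\mathbf a\subset\{1,\dots,r\}$ write $\nabla\psi_{\mathbf a}=\bigwedge_{a\in\mathbf a}\nabla\psi_a$. The following is the multiplicative form of Solomon's theorem \cite{Sol}, with Solomon's proof.

\begin{lemma}\label{solomon}
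Each $f\in\Omega^*$ is uniquely of the form $\sum_{\mathbf a}c_{\mathbf a}\nabla\psi_{\mathbf a}$, with $c_{\mathbf a}\in\OO[\widetilde T]^W=\OO[\widetilde G]^{\widetilde G}$.
\end{lemma}

\begin{proof}
The anti-invariant elements of $\OO[\widetilde T]$ are the invariant multiples of the Weyl denominator \cite[VI, \S3]{Bou}. In a basis of $\wedge^r\ft$, the Jacobian $\nabla\psi_1\wedge\dots\wedge\nabla\psi_r$ is anti-invariant. Its highest term shows that it is a unit times the Weyl denominator. So the expansion exists uniquely over the fraction field, with invariant coefficients. Wedging with the complement of $\nabla\psi_{\mathbf a}$ shows that $c_{\mathbf a}$ times the Jacobian is an anti-invariant element of $\OO[\widetilde T]$. Hence $c_{\mathbf a}\in\OO[\widetilde T]^W$.
\end{proof}

By uniqueness, each term $c_{\mathbf a}\nabla\psi_{\mathbf a}$ is invariant under the kernel of $\widetilde G\to G^\vee$. In particular $f\in\Omega^1$ extends to an equivariant map $f:G^\vee\to\fg$.

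\subsection{Iwahori level}\label{iwahori}
Let $I\subset K_v$ be the standard Iwahori subgroup, $\Delta_v$ the largest $p$-quotient of $\TT(k_v)$, and $I'=\ker(I\to\Delta_v)$. Put $A_v=\OO[\TT(F_v)/(\TT(F_v)\cap I')]$, identified with $A[\Delta_v]$ by means of $\varpi_v$. There is a homomorphism $\theta:A_v\to\End_{G_v}\OO[G_v/I']$ that sends a dominant element $a\in\TT(F_v)$ to $|\vartheta(a)|_v\,[I'aI']$; see \cite{Vig}. It induces an action of $A$ on $\OO[G_v/I]$. The Satake isomorphism is normalized so that the natural maps
\[
\tr:\OO[G_v/K_v]\to\OO[G_v/I],\qquad\pr:\OO[G_v/I]\to\OO[G_v/K_v]
\]
are $Z$-linear. Class field theory gives a universal character $\chi_v:W_{F_v}\to T^\vee(A_v)$. We fix $\Frob_v,\iota_v\in W_{F_v}$ corresponding to $\varpi_v$ and to the Teichm\"uller lift of $\zeta_v$.

Suppose that $1\le n\le m$, and take coefficients in $\Lambda_n$. The Iwahori--Hecke algebra is then the group algebra of $X_*\rtimes W$, with $\pr\circ\tr=|W|$ and $\tr\circ\pr=\sum_ww$ \cite[\S4.2]{V}. For any module $N$ over this algebra, Galois descent gives
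\begin{equation}\label{descent}
A[1/d]\otimes_ZN^W\xrightarrow{\ \sim\ }N[1/d],
\end{equation}
and under this isomorphism $\sum_ww$ is the trace of $A[1/d]$ over $Z[1/d]$.

Regard $\xi\in\ft$ as a homomorphism $\Delta_v\to\Lambda_n$, as in \S\ref{recollections}, and let $\Delta_v$ act on $\Lambda_n[\varepsilon]$ by $1+\varepsilon\xi$. Then
\[
\Pi_\xi=\OO[G_v/I']\otimes_{\OO[\Delta_v]}\Lambda_n[\varepsilon]
\]
is a self-extension of $\Lambda_n[G_v/I]$ on which $\chi_v(\iota_v)=1+\varepsilon\xi$. For $\lambda$ strictly dominant we have
\begin{equation}\label{factor}
T_{\lambda,\xi}=\pr\circ\,\theta(\lambda)\circ[\Pi_\xi]\circ\tr.
\end{equation}
Indeed, put $g=\lambda(\varpi_v)$. On the $K_v$-cohomology of any smooth representation, the left side is $x\mapsto\mathrm{Cores}(gx\cup\xi)$, with corestriction from $K_\lambda$ \cite[Lemma A.10]{V}. The right side is the same expression with corestriction from $I\cap gIg^{-1}$. This subgroup has index a power of $q$ in $K_\lambda$, and $q=1$ in $\Lambda_n$.

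\section{Setup for patching}

We now list the assumptions, define the symbol, and record what is needed about Taylor--Wiles primes.

\subsection{Chain complexes}
Let $\mathcal P$ be a projective resolution, over $\OO[\G(F)]$, of the zeroth homology of the (possibly disconnected) symmetric space. The functor $\mathcal C(\Pi)=\mathcal P\otimes_{\OO[\G(F)]}\Pi$ is exact on smooth representations of $\G(\mathbf A_f)$, and $\mathcal C(\OO[\G(\mathbf A_f)/U])$ computes $H_*(Y(U),\OO)$. Usual Hecke operators act on it by chain maps. By functoriality in the factor at $v$, derived Hecke operators at $v$ act \emph{in the derived category of modules over the Hecke algebras at the other places}. They lower homological degree. By adjunction, the dual action on cohomology is that of \cite[\S2.6]{V}. We work mostly with homology.

Let $\fm$ be a maximal ideal of the abstract Hecke algebra, with residue field $k$. Let $Q$ be a finite set of good places with $q_v\equiv1$ modulo $p$, and put $\Delta_Q=\prod_{v\in Q}\Delta_v$. Replace $K_v$ by $I'$ for $v\in Q$, and localize the resulting complex at $\fm$, using the Hecke operators outside a sufficiently large finite set. This gives a perfect complex $C_Q$ of flat $\OO[\Delta_Q]$-modules. Let $\mathbb T_Q$ be the algebra of its endomorphisms, in the derived category of $\OO[\Delta_Q]$-modules, generated by the Hecke operators outside $S\cup Q$ and by the $A_v$ for $v\in Q$. We write $\mathbb T_\fm=\mathbb T_\emptyset$.

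\subsection{Assumptions about Galois representations}\label{assumptions}
Let $\overline\rho:\mathrm{Gal}(\overline F/F)\to G^\vee(k)$ be unramified outside $S$. A \emph{Taylor--Wiles prime of level $N$} is a good place $w$ with $q_w\equiv1$ modulo $p^N$, together with a strongly regular element of $T^\vee(k)$ conjugate to $\overline\rho(\Frob_w)$. We use bigness of the image in the following form.
\begin{itemize}
\item[(I)] The Galois invariants of $\fg_k$ are central, and $\fg_k^*(1)$ has no nonzero invariants. Each nonzero class in $H^1(F,\fg_k)$ is nonzero at infinitely many places with strongly regular Frobenius. Each nonzero class in $H^1(F,\fg_k^*(1))$ is nonzero at infinitely many Taylor--Wiles primes of any given level.
\end{itemize}
The usual Chebotarev argument gives (I), for $k$ large, if $\mu_p\not\subset F$ and the image $H$ of $\mathrm{Gal}(\overline F/F(\mu_p))$ is enormous. This means that $H$ has no quotient of order $p$, that $\fg_k^H$ is central, that $H^1(H,\fg_k)=0$, and that every simple submodule of $\fg_k$ has a nonzero vector fixed by a strongly regular element of $H$.

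For each $v\in S$ fix a local deformation condition, that is, a conjugation-invariant quotient of the universal lifting ring. In \cite{V} this is the crystalline condition at $p$ and no condition elsewhere. Let $\rho_Q$, over the ring $R_Q$, be the universal deformation that satisfies these conditions and is unramified outside $S\cup Q$. We choose the representatives $\rho_Q$ compatibly, and omit $Q$ when it is empty.
\begin{itemize}
\item[(II)] For every $Q$ there is a homomorphism $R_Q\to\mathbb T_Q$ such that, for all $f\in Z$:
\begin{itemize}
\item[(a)] if $w\notin S\cup Q$, then $f(\rho_Q(\Frob_w))$ maps to the Hecke operator at $w$ with Satake transform $f$;
\item[(b)] if $v\in Q$ and $\gamma\in W_{F_v}$, then $f(\rho_Q(\gamma))$ maps to $f(\chi_v(\gamma))$.
\end{itemize}
\end{itemize}
Both (I) and (II) are in force from now on.

At a strongly regular point $\varphi$, the differentials of the elements of $Z$ span the dual of $\fg_k/(\Ad\varphi-1)\fg_k$. So by (I), $R_Q$ is topologically generated by elements $f(\rho_Q(\Frob_w))$ with $w$ outside any given finite set. In particular $R$ commutes with all derived Hecke operators on the homology localized at $\fm$.

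\subsection{Selmer groups}\label{selmer}
For a finitely generated $R_Q$-module $L$, let Galois act on $\fg\otimes L$ through $\rho_Q$, and put $L^D=\Hom_{\mathrm{cts}}(\fg\otimes L,\mu_{p^\infty})$. For $v\in S$, derivations of the local ring into $L$ define a subgroup $\mathcal L_v\subset H^1(F_v,\fg\otimes L)$. The group $\Der(R_Q,L)$ consists of the classes unramified outside $S\cup Q$ that lie in every $\mathcal L_v$.

For an $R$-module $L$, let $\WW(L)$ be the Pontryagin dual of $H^1(\OO_F[1/S],L^D)$. Let $\VV(L)$ be its quotient dual to the classes orthogonal to every $\mathcal L_v$. Put
\[
\WW=\WW(R),\qquad\VV=\VV(R).
\]
By (I) no $L^D$ has nonzero invariants. Hence $\WW(\cdot)$ is right exact, $\WW(L)=\WW\otimes_RL$, and $\WW$ and $\VV$ are finitely generated.

We work at a prime $\fp$ of $R$, with residue field $\kappa$, in one of two situations.
\begin{itemize}
\item[(A)] \emph{The minimal case.} Here $\fp$ is the maximal ideal and $\kappa=k$. We assume that $H_*(Y,k)_\fm$ is nonzero and lies in degrees $[q_0,q_0+\delta]$, and that
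\[
\dim\VV(k)-\dim\Der(R,k)=\delta.
\]
\item[(B)] \emph{The rational case.} Here $\fp$ is the kernel of a homomorphism $x:R\to\OO$ and $\kappa=E$. We assume that the generalized eigenspace $H_*(Y,E)_x$ is nonzero, is killed by $\fp$, and lies in degrees $[q_0,q_0+\delta]$, and that
\[
\rank\VV(\OO)-\rank\Der(R,\OO)=\delta.
\]
\end{itemize}
By the Greenberg--Wiles formula, the displayed equalities hold if the representation over $\kappa$ is odd and $\dim\mathcal L_v-\dim H^0(F_v,\fg_\kappa)$ has its expected value: zero for $v\nmid p$, and $[F_v:\Q_p]$ times the number of positive roots for $v\mid p$. The setting of \cite[\S6]{V} falls under (A), with the further restrictions that $\mathbb T_\fm=\Z_p$ and that there is no torsion. The conditions on homology in (B) hold when $x$ is tempered and cuspidal in the sense of \cite[\S1.2]{V}.

\subsection{The symbol}\label{symbol}
We suppose that every element of the image of $\overline\rho$ lifts to $\widetilde G(k)$. This can be arranged by an unramified extension of $\OO$; the symbol and the actions below are canonical, so they descend.

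Let $v$ be good, with $m$ as in \S2. Put $\varphi=\rho(\Frob_v)$ and lift it to $\widetilde\varphi\in\widetilde G(R)$. Suppose first that $n\le m$. If $X\in\fg\otimes R/p^n$ is fixed by $\varphi$, there is a tame cocycle with $\Frob_v\mapsto0$ and $\iota_v\mapsto X$. Pairing with it, by local duality at $v$, defines $[X]_v\in\WW/p^n$. For $f=\sum c_{\mathbf a}\nabla\psi_{\mathbf a}\in\Omega^j\otimes\Lambda_n$ put
\[
[f]_v=\sum_{\mathbf a}c_{\mathbf a}(\widetilde\varphi)\bigwedge_{a\in\mathbf a}[\nabla\psi_a(\widetilde\varphi)]_v\ \in\ \wedge^j_R\VV/p^n.
\]
This does not depend on the lift $\widetilde\varphi$. Now let $n\ge1$ be arbitrary, and define the \emph{symbol} of $\tau\in\HH_v^j(\Lambda_n)$ as follows.
\begin{itemize}
\item[-] If $j=0$, then $\sigma(\tau)$ is the value at $\varphi$ of the Satake transform of $\tau$.
\item[-] If $j>0$ and $n\le m$, then $\sigma(\tau)=[f_\tau]_v$.
\item[-] If $j>0$ and $n>m$, then $f_\tau=p^{n-m}f'$ for a unique $f'\in\Omega^j\otimes\Lambda_m$, and $\sigma(\tau)=p^{n-m}[f']_v$. In particular $\sigma(\tau)=0$ if $m=0$.
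\end{itemize}
The symbol is compatible with reduction of coefficients. In degree one it is always the pairing with the local class $\iota_v\mapsto f_\tau(\varphi)$. For $\tau=T_{\lambda,\xi}$ and $a\in T^\vee$ we have
\begin{equation}\label{fformula}
f_\tau(a)=\sum_{w\in W}\lambda(w^{-1}a)\,w\xi.
\end{equation}
This is the function used to define $[q,\nu,\alpha]$ in \cite[\S8.28]{V}. For $G^\vee=\mathrm{SL}_2$ and the obvious choices, it is the map $g\mapsto2g-\mathrm{trace}(g)$ of \cite[\S1.5]{V}.

\subsection{Taylor--Wiles sets}
Let $\Sigma$ be a finite set of good places. A \emph{Taylor--Wiles set of level $N$ for $\Sigma$} is a finite set $Q$ of Taylor--Wiles primes of level $N$, disjoint from $\Sigma$, such that
\[
H^1(\OO_F[1/S\Sigma],\fg_k^*(1))\to\bigoplus_{w\in Q}H^1(F_w,\fg_k^*(1))
\]
is injective. No local condition is imposed on the source. By (I) such sets exist, avoiding any given finite set, and of any size exceeding a bound that depends only on $|\Sigma|$.

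At $w\in Q$ every deformation can be conjugated into $T^\vee$, compatibly with the chosen element of $T^\vee(k)$ \cite[Lemma 6.12]{V}. Inertia then gives a map $\OO[\Delta_Q]\to R_Q$ with $R_Q\otimes_{\OO[\Delta_Q]}\OO=R$. Let $C_Q^\circ$ be the localization of $C_Q$ at the maximal ideals of the $A_w$ given by the chosen elements. On $C_Q^\circ$, the $T^\vee$-valued character at $w$ equals $\chi_w$. Indeed, on Frobenius elements the two have the same reduction and, by (II)(b), the same image in $T^\vee/W$, over which $T^\vee$ is \'etale at this point. So the action of $\Delta_Q$ through $R_Q$ is the natural one. The same remarks apply with additional level at places of $\Sigma$.

\begin{lemma}\label{TW}
Let $Q$ be a Taylor--Wiles set of level $N$ for $\Sigma$, and let $L$ be a finite $R_Q$-module killed by $p^N$.
\begin{itemize}
\item[(a)] The map $H^1(\OO_F[1/S\Sigma Q],\fg\otimes L)\to\bigoplus_{v\in S\cup\Sigma}H^1(F_v,\fg\otimes L)$ is onto.
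\item[(b)] If $L$ is an $R$-module, there is an exact sequence
\[
0\to\Der(R,L)\to\Der(R_Q,L)\to\Der(\OO[\Delta_Q],L)\to\VV(L)\to0,
\]
in which the map to $\VV(L)$ is the sum of the local pairings at $Q$.
\item[(c)] The symbols of the $\HH^1_w(\Lambda_N)$, for $w\in Q$, generate the $R$-module $\VV/p^N$.
\item[(d)] The maps $\tr$ induce a quasi-isomorphism $C_\emptyset\to C_Q^\circ\otimes_{\OO[\Delta_Q]}\OO$, compatible with derived Hecke operators at $\Sigma$. The same holds with additional level $I'$ at places of $\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
A class in $H^1(\OO_F[1/S\Sigma Q],L^D)$ that vanishes at $Q$ is zero. For $L=k$ this is the definition of $Q$. The general case follows by induction on the length of $L$, because $H^0(F_w,L^D)=\Hom(\ft\otimes L,\mu_{p^N})$ is exact in $L$ for $w\in Q$. Now (a) and (b) follow from Poitou--Tate duality, since $\Der(\OO[\Delta_Q],L)$ is the sum over $Q$ of the quotients $H^1/H^1_{\mathrm{ur}}$.

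For (c) we may reduce modulo the maximal ideal of $R$. At a strongly regular $\varphi$ the values $f(\varphi)$, $f\in\Omega^1$, span $\fg_k^\varphi$, by Galois descent. This space is dual to $H^1_{\mathrm{ur}}(F_w,\fg_k^*(1))$. So the symbols span $\WW(k)$.

Part (d) can be checked modulo $\varpi$. By (II)(b), the homology at Iwahori level is supported, over the copy of $Z$ at $w\in Q$, at the image of $\overline\rho(\Frob_w)$. There $T^\vee\to T^\vee/W$ is a split Galois covering, and we conclude by descent as in \eqref{descent}. Compare \cite[\S6.5]{V}.
\end{proof}

\section{Patching and the derived Hecke algebra}\label{patching}

We patch while carrying along the derived Hecke operators at some spectator primes. The outcome is an $\Ext$-algebra in which both these operators and their symbols can be computed.

\subsection{Extracting the limit}\label{limit}
Let $\UU$ be an ultrafilter on an index set. Limits, and the phrase ``almost all $i$'', refer to $\UU$. Suppose given tuples $\Sigma_i$ of good places, of constant length. For each $i$ choose Hecke operators $t_{i,1},\dots,t_{i,l}$ at places outside $S\cup\Sigma_i$, with images in $\fp$, that topologically generate $R$ and also $R_{\{v\}}$ for each $v\in\Sigma_i$ with $q_v\equiv1$ modulo $p$. The tangent spaces of these rings have bounded dimension, so $l$ can be taken constant. Then choose Taylor--Wiles sets $Q_i$ for $\Sigma_i$, avoiding the places just used, of constant size and with levels tending to infinity. Put $e=r|Q_i|$ and
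\[
\sS=\OO[[s_1,\dots,s_e]],\qquad\sP=\sS[[t_1,\dots,t_l]].
\]
Sending the $1+s_b$ to generators of the cyclic factors of $\Delta_{Q_i}$, and $t_c$ to $t_{i,c}$, gives surjections $\sP\to R_{Q_i}$. Let $\sJ$ be the ideal of limits of sequences in their kernels, and put $\sR=\sP/\sJ$. Modulo any fixed power of the maximal ideal, $\sR=R_{Q_i}$ for almost all $i$. In the limit we get $\sR/(s)=R$, and we write $\fp$ also for the preimages of $\fp$ in $\sR$ and $\sP$. By Lemma \ref{TW}(b) and compactness, every finitely generated $R$-module $L$ gives an exact sequence
\begin{equation}\label{PT}
0\to\Der(R,L)\to\Der(\sR,L)\to\Der(\sS,L)\to\VV(L)\to0.
\end{equation}

Let $n_i\le\infty$ have limit $n\le\infty$; we read $p^\infty$ as $0$. Let $\XX_i$ be complexes of $\Lambda_{n_i}[\Delta_{Q_i}][[t]]$-modules, in homological degrees $\ge0$ and flat over $\Lambda_{n_i}[\Delta_{Q_i}]$. Using ultraproducts, define
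\[
\XX_\infty=\varprojlim_a\ \prod\nolimits_\UU\XX_i/\fm_\sS^a\XX_i.
\]
This is a complex of $\sP/p^n$-modules, and the ring $\prod_i\sP$ acts on it. The construction is exact and preserves homotopies and quasi-isomorphisms, so it passes to derived categories. A sequence of endomorphisms that vanish in the derived categories of the $\Lambda_{n_i}[\Delta_{Q_i}]$ induces zero on $H_*(\XX_\infty)$.

Call the sequence \emph{bounded} if the $\XX_i$ are quasi-isomorphic over $\Lambda_{n_i}[\Delta_{Q_i}]$ to free complexes of bounded total rank, in a bounded range of degrees. Their minimal free resolutions $F_i$ over $\Lambda_{n_i}[\Delta_{Q_i}][[t]]$ then also have bounded ranks and degrees. Choosing bases and taking limits of matrices gives a finite free complex $F_\infty$ over $\sP/p^n$.

\begin{lemma}\label{bounded}
For a bounded sequence, $\XX_\infty$ is quasi-isomorphic to $F_\infty$, compatibly with morphisms. In particular $(f_i)\in\prod_i\sP$ acts on its homology as $\lim f_i$. For each finite $\sS/p^n$-module $L$ we have $H_*(F_\infty\otimes_\sS L)=\prod_\UU H_*(\XX_i\otimes_\sS L)$.
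\end{lemma}

\begin{proof}
Taking limits of coordinates gives a map $\prod_\UU(F_i\otimes_\sS L)\to F_\infty\otimes_\sS L$. The sequence $t_1,\dots,t_l$ is regular on the terms of both sides, and the map is an isomorphism modulo $(t)$. The source has finite homology, so the cone has finitely generated homology over $\sP$. By Nakayama's lemma the cone is acyclic. Finally take $L=\sS/(p^n,\fm_\sS^a)$ and pass to the inverse limit.
\end{proof}

Let $C_i$ be the complex $C^\circ_{Q_i}$, with scalars extended from polynomials to power series in $t$. This does not change its homology. The sequence $(C_i)$ is bounded by Lemma \ref{TW}(d). Call its limit $\sC$. By (II), $\sJ$ kills $H_*(\sC)$. Moreover
\begin{equation}\label{control}
H_*(\sC\otimes^{\mathbf L}_\sS L)=H_*(Y,L)_\fm
\end{equation}
for every finitely generated $\OO$-module $L$, with $\sP$ acting through $R$. The next result is the argument of Calegari--Geraghty, run over $\sP$.

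\begin{prop}\label{free}
In either case (A) or (B), the ideal $\sJ_\fp$ is generated by $\delta+l$ elements whose differentials are linearly independent over $\kappa$. The complex $\sC_\fp$ has homology only in degree $q_0$. This homology $\sM$ is free over $\sR_\fp$, of rank $\mu=\dim_\kappa(H_{q_0}(Y,\OO)_\fm\otimes_R\kappa)$.
\end{prop}

\begin{proof}
By \eqref{PT}, $\Der(\sR,\kappa)$ has dimension $e-\delta$. So $\sJ$ contains $\delta+l$ elements with independent differentials. Let $\sJ_0\subset\sP_\fp$ be the ideal they generate; then $\sP_\fp/\sJ_0$ is regular, of codimension $\delta+l$. By \eqref{control}, the minimal free resolution of $\sC_\fp$ is nonzero and lies in degrees $[q_0,q_0+\delta+l]$.

Over a regular local ring, a finite free complex of length $c$ whose homology has support of codimension $\ge c$ is a resolution of its lowest homology \cite[Lemma 6.2]{CG}. So $\sC_\fp=\sM[q_0]$, and $\sM$ has projective dimension at most $\delta+l$. Thus $\sM$ is a nonzero maximal Cohen--Macaulay module over $\sP_\fp/\sJ_0$. It is therefore free, and $\sJ_\fp=\sJ_0$. The rank is given by \eqref{control}.
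\end{proof}

\subsection{The $\Ext$-algebra}\label{ext}
Put $\sN=\Hom_\sR(\sJ/\sJ^2,\sR)_\fp$. The Koszul resolution (compare \cite[Appendix B]{V}) gives, for $n\le\infty$, an isomorphism of algebras
\[
\sE^*_n:=\Ext^*_{\sP/p^n}(\sC/p^n,\sC/p^n)_\fp=\bigl(\wedge^*\sN\otimes_{\sR_\fp}\End(\sM)\bigr)/p^n.
\]
In degree one, a self-extension of $\sM/p^n$ corresponds to the map $\sJ\to\End(\sM/p^n)$ given by the action of $\sJ$ on it.

Each element of $\sN$ is the restriction of some $D\in\Der(\sP,\sR)_\fp$. The corresponding extension is $\sM[\varepsilon]$, with $y\in\sP$ acting as $y+\varepsilon D(y)$. By \eqref{control}, the localization at $\fp$ of $H_{q_0+*}(Y,L)_\fm$ is the Koszul homology $H_*(s_1,\dots,s_e;\sM\otimes_\OO L)$. On it, the connecting map of this extension is \emph{contraction with the vector $(Ds_1,\dots,Ds_e)$}. In particular the $\partial/\partial t_c$ act by zero.

Send $D|_\sJ$ to minus the image of $D|_\sS$ under \eqref{PT}. This defines a surjection
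\begin{equation}\label{NtoV}
\sN\to\VV_\fp.
\end{equation}
By Proposition \ref{free}, $\Der(\sR,L)_\fp=\Der(\sR,\sR)_\fp\otimes_\sR L$. Hence the kernel of \eqref{NtoV} is generated by $(s)\sN$ and the $\partial/\partial t_c$, and also $\VV(L)_\fp=\VV_\fp\otimes_RL$. So the action of $\wedge^*\sN$ on homology descends to an action of $\wedge^*_R\VV_\fp$, natural in $L$. For the moment it depends on the choices in \S\ref{limit}.

Fix one entry $v_i$ of the tuples $\Sigma_i$, and put $\varphi=\lim\rho_{Q_i}(\Frob_{v_i})\in G^\vee(\sR)$. The next lemma is the reason for the definition of a Taylor--Wiles set for $\Sigma$.

\begin{lemma}\label{generic}
If $f\in Z$ is nonzero modulo $\varpi$, then $f(\varphi)$ is not a zero divisor on $\sE_n^*$.
\end{lemma}

\begin{proof}
By Lemma \ref{TW}(a), any unramified class at $v_i$ comes from a global class that vanishes at the other places of $S\cup\Sigma_i$. Apply this with $L=k$ in case (A), and with $L=\Lambda_N$ for all $N$ in case (B). In the limit we find that
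\[
\Der(\sR,\kappa)\to\fg_\kappa/(\Ad\varphi-1)\fg_\kappa,\qquad D\mapsto D(\varphi)\varphi^{-1},
\]
is onto. Let $\widehat\sR$ be the completion of $\sR_\fp\otimes_\OO\kappa$, a power series ring over $\kappa$. The map $G^\vee_\kappa\times\mathrm{Spf}\,\widehat\sR\to G^\vee_\kappa$ given by $(g,y)\mapsto g\varphi(y)g^{-1}$ is then surjective on tangent spaces at $g=1$, so it is formally smooth there. Hence it pulls back the nonzero function $f$ to a nonzero function. That is, $f(\varphi)\neq0$ in the domain $\sR_\fp\otimes_\OO\kappa$. As $\sR_\fp$ is a domain flat over $\OO$, and $\sE_n^*$ is free over $\sR_\fp/p^n$, the lemma follows.
\end{proof}

\subsection{Sequences of operators}\label{sequences}
Operators $\tau_i\in\HH^j_{v_i}(\Lambda_{n_i})$ act on the $C_i/p^{n_i}$, in the derived categories of $\Lambda_{n_i}[\Delta_{Q_i}][[t]]$-modules. So they define a class $\tau_\infty\in\sE^j_n$. By Lemmas \ref{TW}(d) and \ref{bounded}, it induces on the homology of $Y$ the limit of the $\tau_i$. Fix a nonprincipal ultrafilter on $\mathbf N$. We use the construction in the following two ways.
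\begin{itemize}
\item[-] In case (A), the index set is $\mathbf N$, and $\Sigma_i$, $t_{i,c}$, $n_i$, $\tau_i$ do not depend on $i$.
\item[-] In case (B), the indices are pairs $i=(N,N')$, and $\lim_\UU$ is the iterated limit $\lim_N\lim_{N'}$. The data $\Sigma_i$, $t_{i,c}$, $n_i$, $\tau_i$ depend only on $N$, we have $n=\infty$, and $Q_i$ has level $N'$.
\end{itemize}

\begin{lemma}\label{torsion}
If $j>0$, $q_{v_i}\equiv1$ modulo $p$, and each $\tau_i$ lifts to $\HH^j_{v_i}(\OO)$, then $\tau_\infty=0$.
\end{lemma}

\begin{proof}
We may replace the $\tau_i$ by their lifts, so that $n_i=\infty$. Each is torsion by Lemma \ref{generators}(b). In case (A) the sequence is constant, so $\tau_\infty$ is a torsion element of the $\OO$-flat module $\sE_\infty^j$.

In case (B), first take the limit over $N'$. This gives finite free complexes $F_N$ over $\sP$, and cocycles $\tau_N$ in $\Hom(F_N,F_N)$ whose cohomology classes are torsion. They converge to $F_\infty$ and $\tau_\infty$. Here $\fp=(s,t)\subset\sP$. Fix $a\ge1$, and for $N\le\infty$ consider the finite free $\OO$-complex
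\[
\Hom_\sP(F_N,F_N)\otimes_\sP\sP/\fp^a.
\]
Proposition \ref{free} applies to each $F_N$. Over the completion of $\sP_\fp$, it shows that $F_N$ is equivalent to $\mu$ copies of the Koszul complex on $\delta+l$ members of a coordinate system. So the Betti numbers over $E$ of the displayed complex do not depend on $N\le\infty$. Therefore the ranks of its differentials are the same for almost all $N$ as for $N=\infty$.

Among matrices of a fixed rank, the condition that a vector lie in the $E$-span of the columns is the vanishing of certain minors, so it passes to the limit. Thus $\tau_\infty$ is a coboundary in $\Hom(F_\infty,F_\infty)\otimes\sP_\fp/\fp^a$ for every $a$. By the Artin--Rees lemma and Krull's intersection theorem, it vanishes in $\sE^j_\infty$.
\end{proof}

\section{The reciprocity law}

We now compute $\tau_\infty$ for an arbitrary sequence of operators, and deduce the main theorem. The notation is that of \S\ref{sequences}, with every $n_i$ finite.

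\begin{prop}\label{key}
The class $\tau_\infty$ lies in $\wedge^j\sN/p^n\subset\sE_n^j$. Under \eqref{NtoV} it maps to the image of $\lim\sigma(\tau_i)$ in $\wedge^j_R\VV_\fp/p^n$.
\end{prop}

For $j=0$ this follows from (II)(a). The proof for $j>0$ occupies \S\S\ref{step1}--\ref{step3}. Let $p^{m_i}$ be the exact power of $p$ dividing $q_{v_i}-1$. Until \S\ref{step3} we suppose that $n_i\le m_i$ for all $i$. Every element of $\AAA$ then gives a sequence of operators, and we obtain an algebra homomorphism
\[
\Phi:\AAA\to\sE_n^*.
\]

\subsection{The Galois side}\label{step1}
The maps $\sP\to R_{Q_i\cup\{v_i\}}$ are onto, by the choice of the $t_{i,c}$. Let $\sR'=\sP/\sJ'$ be their limit, so that $\sJ'\subset\sJ$. Let $\varphi',\iota'\in G^\vee(\sR')$ be the limits of the images of $\Frob_{v_i}$ and $\iota_{v_i}$. They satisfy the relation of the tame Galois group, with exponent $q=\lim q_{v_i}$. This is an integer congruent to $1$ modulo $p^n$; in case (B) it equals $1$.

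The ideal $\sJ/\sJ'$ is generated by the coordinates of $\iota'$ in a chart centred at the identity, since this is so for each $i$. Hence for each $y\in\sJ$ there is $\ell_y\in\fg^*\otimes\sR$ with the following property:
\begin{equation}\label{ell}
\text{in any $\sR'$-algebra where $\sJ^2=0$, writing $\iota'=1+\Xi$, we have $y=\ell_y(\Xi)$.}
\end{equation}

Lift $\varphi$ to $\widetilde\varphi\in\widetilde G(\sR)$ and put $X_a=\nabla\psi_a(\widetilde\varphi)$. Let $L$ be a finite quotient of $\sR/p^n$. For almost all $i$, Lemma \ref{TW}(a) gives a global class with coefficients in $\fg\otimes L$ that sends $\iota_{v_i}$ to $X_a$ and vanishes at the other places of $S\cup\Sigma_i$. By compactness we obtain a derivation
\[
D_a:\sR'\to\sR/p^n,\qquad D_a(\iota')=X_a.
\]
Its restriction $\nu_a\in\sN/p^n$ to $\sJ$ is $y\mapsto\ell_y(X_a)$, by \eqref{ell}.

Now let $L$ be a finite quotient of $R/p^n$, and pair the global class given by $D_a$ with a class in the dual Selmer group. The local invariants sum to zero, and those at $S$ vanish. Those at $Q_i$ give the image of $D_a|_\sS$ in $\VV(L)$, and the one at $v_i$ gives $[X_a]_{v_i}$. Therefore \eqref{NtoV} sends $\nu_a$ to the limit of the classes $[\nabla\psi_a(\widetilde\varphi)]_{v_i}$ of \S\ref{symbol}.

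By Lemma \ref{solomon} we can define a second algebra homomorphism
\[
\Psi:\AAA\to\wedge^*\sN/p^n,\qquad\Psi(\tau)=\sum_{\mathbf a}c_{\mathbf a}(\widetilde\varphi)\bigwedge_{a\in\mathbf a}\nu_a\quad\text{if }f_\tau=\sum_{\mathbf a}c_{\mathbf a}\nabla\psi_{\mathbf a}.
\]
We have just shown that $\Psi(\tau)$ maps to the limit of the symbols of $\tau$. In degree one, $\Psi(\tau)$ is $y\mapsto\ell_y(f_\tau(\varphi))$.

\begin{lemma}\label{degreeone}
If $\lambda$ is strictly dominant and $\xi\in\wedge^1\ft$, then $\Phi(T_{\lambda,\xi})=\Psi(T_{\lambda,\xi})$.
\end{lemma}

\begin{proof}
In the definition of $C_i/p^{n_i}$, replace the factor $\Lambda_{n_i}[G_v/K_v]$ at $v=v_i$ by $\Lambda_{n_i}[G_v/I]$ or by $\Pi_\xi$. Form the limit complexes, take their homology, localize at $\fp$, and invert $\theta(d)$. Call the results $\sH_I$ and $\sH_\xi$. By \eqref{descent} and (II)(a),
\[
\sH_I=\sB\otimes_{\sR_\fp}\sM,\qquad\text{where }\sB=A[1/d]\otimes_Z\sR_\fp/p^n
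\]
and $Z$ maps to $\sR$ by evaluation at $\varphi$. Here $\tr$ is the obvious map from $\sM/p^n$, and $\pr$ is induced by the trace of $\sB$. In particular $\sH_I$ lies in degree $q_0$, and we have an exact sequence
\begin{equation}\label{extension}
0\to\sH_I\to\sH_\xi\to\sH_I\to0.
\end{equation}
The element $\varepsilon$ acts on $\sH_\xi$ as the projection followed by the inclusion.

In case (B) these sequences of complexes need not be bounded, so we must check that $\prod_i\sP$ acts on $\sH_\xi$ through the limit map. Let $\mathfrak n$ be the ideal of sequences with limit zero. It kills $H_*(\sC/p^n)$ by Lemma \ref{bounded}, hence it kills $\sH_I$, and so $\mathfrak n^2$ kills $\sH_\xi$. But $\mathfrak n=\mathfrak n^2$: if $z_1,\dots,z_c$ generate $\fm_\sP$, then $\fm_\sP^{2bc}\subset(z_1^{2b},\dots,z_c^{2b})$ for all $b$. It follows from (II) that $\sR'$ acts on $\sH_\xi$, and that the identities (II)(b) hold there for $\varphi'$ and $\varphi'\iota'$.

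Let $\sB_\xi$ be the image of $\sR'_\fp\otimes A[1/d][\varepsilon]$ in $\End(\sH_\xi)$, and let $a\in T^\vee(A)$ be the tautological point. Over $\sB_\xi$, those identities say that $\varphi'$ has the same invariants as $a$, and that $\varphi'\iota'$ has the same invariants as $a(1+\varepsilon\xi)$. Over an \'etale cover we may therefore write $\varphi'=gag^{-1}$.

By \eqref{extension}, $\sJ^2=0$ in $\sB_\xi$. So $\iota'=1+\Xi$ and $\iota'^q=1+q\Xi=\iota'$. Thus $\iota'$ commutes with $\varphi'$, and $g^{-1}\iota'g$ lies in $T^\vee$. The two points $a\cdot g^{-1}\iota'g$ and $a(1+\varepsilon\xi)$ of $T^\vee$ agree modulo a nilpotent ideal and have the same image in $T^\vee/W$. The quotient map is \'etale where $d$ is invertible, so they are equal:
\begin{equation}\label{inertia}
\iota'=1+\varepsilon\Ad(g)\xi.
\end{equation}

By \eqref{ell}, an element $y\in\sJ$ therefore acts on \eqref{extension} through the scalar $\ell_y(\Ad(g)\xi)\in\sB$. This is well defined because $g$ is unique up to right multiplication by $T^\vee$. By \eqref{factor}, the class $\Phi(T_{\lambda,\xi})$ is obtained, after inverting $d(\varphi)$, by pulling back \eqref{extension} along $\tr$ and pushing out along $\pr\circ\,\theta(\lambda)$. So it is
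\[
y\mapsto\ell_y\bigl(\mathrm{Trace}_{\sB}(\lambda(a)\Ad(g)\xi)\bigr).
\]
To compute the trace, pass to a cover and conjugate $\varphi$ into $T^\vee$. The points of $\sB$ are then $a=w^{-1}\varphi$ for $w\in W$, and at such a point $\Ad(g)\xi=w\xi$. By \eqref{fformula} the trace is $f_{T_{\lambda,\xi}}(\varphi)$. This proves the equality after inverting $d(\varphi)$, which is enough by Lemma \ref{generic}.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{key}}\label{step3}
The homomorphisms $\Phi$ and $\Psi$ agree on $Z$, and on the generators of degree one in Lemma \ref{generators}(c). Both kill the generators of degree two: $\Psi$ by definition, and $\Phi$ by Lemma \ref{torsion}. So they agree after inverting $d(\varphi)$. By Lemma \ref{generic}, $\Phi=\Psi$.

A general sequence with $n_i\le m_i$ can be written $\tau_i=\sum_cz_{i,c}h_c$, where the $h_c$ are finitely many generators of the $Z$-module $\AAA^j$ and $z_{i,c}\in Z$. The proposition for it follows from $\Phi=\Psi$ and the case $j=0$. There remain two possibilities.

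Suppose that $m_i=0$ for almost all $i$, so that the symbols vanish. Fix a strictly dominant $\lambda$. The Satake transforms of the operators $T_{\lambda,1}$ at $v_i$ have bounded support, and their leading coefficients are units. So they have a limit $f\in Z$ that is nonzero modulo $\varpi$. Lemma \ref{generators}(a) gives $f(\varphi)\tau_\infty=0$, and Lemma \ref{generic} gives $\tau_\infty=0$.

Suppose finally that $0<m_i<n_i$ for almost all $i$. In case (A), write $\tau=\tau_0+p^{n-m}\tau_1$ as in Lemma \ref{generators}(b). We have $f_{\tau_0}=0$, since $\Omega^j$ is torsion-free, so $\sigma(\tau)=p^{n-m}\sigma(\tau_1)$. The term $\tau_0$ contributes nothing to $\tau_\infty$ by Lemma \ref{torsion}, and $\tau_1$ has been treated. In case (B), if $m_i$ tends to infinity, we reduce $\tau_i$ modulo $p^{m_i}$, which changes neither limit. If $m_i$ is bounded, then $\tau_\infty$ is a torsion element of an $E$-vector space, while $\sigma(\tau_i)$ is divisible by $p^{n_i-m_i}$. So both limits vanish. \qed

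\begin{theorem}\label{main}
Assume (I), (II) and (A). There is a unique graded action of $\wedge^*_R\VV$ on the groups $H^*(Y,\Lambda_n)_\fm$, for $1\le n\le\infty$, that extends the action of $R$, commutes with reduction of coefficients, and has the following property.

For every good place $v$, every finite $n$ and every $\tau\in\HH_v(\Lambda_n)$, the actions of $\tau$ and of $\sigma(\tau)$ on $H^*(Y,\Lambda_n)_\fm$ coincide.
\end{theorem}

\begin{proof}
Let $\Sigma$ be a finite set of good places. Then \S\ref{ext} gives an action on $H_*(Y,L)_\fm$, natural in the finite $\OO$-module $L$. By duality it gives compatible actions on the $H^*(Y,\Lambda_n)_\fm$. By Proposition \ref{key} these have the stated property for all $v\in\Sigma$.

Once $\Sigma$ contains a Taylor--Wiles set of level $n$, Lemma \ref{TW}(c) shows that this property determines the action on $H^*(Y,\Lambda_n)_\fm$. So for each $n$ the action is independent of all choices for $\Sigma$ large. This proves existence and uniqueness for finite $n$. For $n=\infty$ take the inverse limit.
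\end{proof}

In the setting of \cite[Theorem 8.5]{V} we have $R=\Z_p$. By \eqref{PT} and Proposition \ref{free}, $\VV$ is then free of rank $\delta$, so it is the module $\mathsf V$. Theorem \ref{main} shows that one may take $a(n)=n$. It also shows that
\[
[q,\nu,\alpha]=[q',\nu',\alpha']\quad\Longrightarrow\quad T_{q,\nu,\alpha}=T_{q',\nu',\alpha'}\ \text{ on }H^*(Y,\Z/p^n)_\fm
\]
for all good primes $q,q'$, which is the implication asked for in \cite[\S1.5]{V}.

\begin{prop}\label{nilpotent}
Theorem \ref{main} remains true if, at the places that are not Taylor--Wiles primes, (II)(b) holds only modulo an ideal of $\mathbb T_Q$ that is nilpotent of exponent independent of $Q$.
\end{prop}

\begin{proof}
At such a place $v$, (II)(b) was used only to prove \eqref{inertia}. It is enough to have \eqref{inertia} after localizing at the prime $\eta=\sJ+(\varpi)$, because $\sE^*_n$ embeds in its localization there.

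Patch with level $I'$ at $v$ and coefficients in $\OO$. As $v$ is fixed, this sequence is bounded, by Lemma \ref{TW}(d). The operator $\theta(d)$ differs from $d(\varphi')$ by a nilpotent, so it is invertible at $\eta$ by Lemma \ref{generic}. Modulo $\varpi$, the limit complex is an iterated extension of copies of the complex at level $I$, which at $\eta$ has homology only in degree $q_0$, by \eqref{descent}. So the homology at level $I'$ is, at $\eta$, a single $\OO$-flat module $\sM'$, and $(\sH_\xi)_\eta=\sM'\otimes_{\OO[\Delta_v]}\Lambda_n[\varepsilon]$.

The image of $\sR'_\eta\otimes A_v$ in $\End(\sM')$ is semilocal and flat over $\OO$. Complete it and pass to a finite \'etale cover. We can then write $\varphi'=ga'g^{-1}$, where $a'\in T^\vee$ is congruent to $a$ modulo nilpotents. The proof of \cite[Lemma 6.12]{V} shows that $g^{-1}\iota'g$ lies in $T^\vee$, so its order divides $q-1$. By \'etaleness it is congruent to $\chi_v(\iota_v)$ modulo nilpotents. Both points have finite order and the ring has no $p$-torsion, so they are equal. On $\sH_I$ the points $a'$ and $a$ have exactly the same invariants, by (II)(a), so they coincide there. This gives \eqref{inertia}.
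\end{proof}

\section{The global derived Hecke algebra}

Recall from \cite[\S2.13]{V} that $\gH$ consists of the endomorphisms of $H^*(Y,\OO)$ that are limits of compatible systems $(u_n)$, where $u_n$ lies in the algebra of endomorphisms of $H^*(Y,\Lambda_n)$ generated by all the $\HH_v(\Lambda_n)$. We now determine its image in cases (A) and (B).

\subsection{A Koszul computation}\label{koszul}
Suppose that the ideal $(s_1,\dots,s_e)$ of $\sR_\fp$ is generated by a regular sequence of length $e-\delta$. After a change of basis in $\sR_\fp^e$, the Koszul complex is that of this regular sequence followed by $\delta$ zeros. Its homology is $\wedge^*(R_\fp^\delta)$, on which the contractions generate the exterior algebra of the dual of $R_\fp^\delta$. The homology is free of rank one over this algebra, generated in degree $\delta$. Its $R_\fp$-dual is also free of rank one, generated in degree $0$.

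\begin{theorem}\label{integral}
Assume (I), (II) and (A). Then $R=\mathbb T_\fm$, and the algebras $\gH$ and $\wedge^*_R\VV$ have the same image $\gH_\fm$ in $\End H^*(Y,\OO)_\fm$. The following are equivalent:
\begin{itemize}
\item[(i)] $H^*(Y,\OO)_\fm$ is generated over $\gH$ by $H^{q_0}(Y,\OO)_\fm$;
\item[(ii)] $\mathbb T_\fm$ is a complete intersection, flat over $\OO$;
\item[(iii)] $\gH_\fm$ is the exterior algebra of a free $\mathbb T_\fm$-module of rank $\delta$, and $H^*(Y,\OO)_\fm$ is free over it with a basis in degree $q_0$.
\end{itemize}
\end{theorem}

\begin{proof}
The surjection $R\to\mathbb T_\fm$ is injective because $H_{q_0}(Y,\OO)_\fm=\sM/(s)$ is free over $R$.

Let $(u_n)$ define an element of $\gH$. By Theorem \ref{main}, there are elements of $\wedge^*_R\VV$ that agree with $u_n$ on the image of $H^*(Y,\OO)_\fm$. They form a decreasing sequence of nonempty compact sets, and a point of the intersection acts as $\lim u_n$. Conversely, by Lemma \ref{TW}(c), an element of $\wedge^*_R\VV$ acts modulo each $p^n$ as a polynomial in local derived Hecke operators. A subsequence of these polynomials converges on the whole cohomology, and its limit lies in $\gH$.

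The module $\sM$ is finite over $\sS$ and Cohen--Macaulay of codimension $\delta$. So $\sM^\dagger=\Ext^\delta_\sS(\sM,\sS)$ is maximal Cohen--Macaulay, hence free, over $\sR\simeq\OO[[y_1,\dots,y_{e-\delta}]]$. We have
\[
H^{q_0+j}(Y,\OO)_\fm=\Ext^j_\sS(\sM,\OO)=H_{\delta-j}(s_1,\dots,s_e;\sM^\dagger).
\]
The $R$-module $\VV$ is generated by the images of the $\partial/\partial s_b$. The formula of \S\ref{ext} attaches to $\partial/\partial s_b$ a self-extension of every $\sS$-module, in an exact and functorial way. So on $\Ext^*_\sS(\sM,\OO)$ it acts, up to sign, through the corresponding class in $\Ext^1_\sS(\OO,\OO)$. That class is contraction with the $b$th coordinate on the Koszul resolution of $\OO$. Thus $\gH_\fm$ is generated by $R$ and the contractions.

If (ii) holds, the kernel $(s)$ of $\sR\to R$ is generated by a regular sequence of length $e-\delta$, and \S\ref{koszul} gives (iii). Clearly (iii) implies (i).

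Assume (i). Then $H_0(s;\sR)=R$ is generated by $\delta$-fold contractions of $\delta$-cycles. So some cycle in $\wedge^\delta\sR^e$ has a unit coefficient, say the one indexed by the last $\delta$ coordinates. Contract it with all but one of these coordinates. The resulting $1$-cycle expresses the remaining $s_b$ in terms of $s_1,\dots,s_{e-\delta}$. Hence $R=\sR/(s_1,\dots,s_{e-\delta})$. Since $R/\varpi$ is finite, $s_1,\dots,s_{e-\delta},\varpi$ is a system of parameters of the regular ring $\sR$, and so a regular sequence. This is (ii).
\end{proof}

In case (B) put $V=\VV(\OO)\otimes E$. It is the dual of the Selmer group of $\Ad^*\rho_x(1)\otimes E$ for the conditions orthogonal to the $\mathcal L_v$. When the $\mathcal L_v\otimes E$ are the Bloch--Kato conditions, it is the dual of $H^1_f(F,\Ad^*\rho_x(1)\otimes E)$. Call a sequence $\tau_N\in\HH^j_{v_N}(\Lambda_{n_N})$, at arbitrary good places $v_N$, \emph{convergent} if $n_N\to\infty$, if its action on each $H^*(Y,\Lambda_n)$ is eventually constant, and if its symbols converge. Every sequence with $n_N\to\infty$ has a convergent subsequence.

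\begin{theorem}\label{rational}
Assume (I), (II) and (B). Then $\dim_EV=\delta$, and there is a unique action of $\wedge^*V$ on $H^*(Y,E)_x$ such that $\lim\tau_N$ acts as $\lim\sigma(\tau_N)$ for every convergent sequence. The map
\[
H^{q_0}(Y,E)_x\otimes\wedge^*V\to H^*(Y,E)_x
\]
is an isomorphism, and the image of $\gH\otimes E$ in $\End H^*(Y,E)_x$ is exactly $\wedge^*V$.
\end{theorem}

\begin{proof}
The module $H_{q_0}(Y,E)_x=\sM/(s)$ is free over $R_\fp$ and is killed by $\fp$. So $R_\fp=E$. Hence $\VV_\fp=V$, this space has dimension $\delta$, and $(s)$ is the maximal ideal of the regular ring $\sR_\fp$. By \S\ref{koszul}, any action of $\wedge^*V$ produced by \S\ref{ext} makes the displayed map an isomorphism.

By Lemma \ref{TW}(c), the finiteness of $\AAA^1$ over $Z$, and Nakayama's lemma, there are finitely many convergent sequences of degree one whose limit symbols generate $\VV$. Always include their places among the entries of $\Sigma_i$. By Proposition \ref{key}, the action of $\wedge^*V$ is then determined by the limits of these sequences, so it is independent of all other choices. Given any further convergent sequence, add its places as one more entry, and apply Proposition \ref{key} again. This proves existence and uniqueness, and shows that the image of $\gH\otimes E$ contains $\wedge^*V$.

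Conversely, let $(u_N)$ define an element of $\gH$. On $H^*(Y,\Lambda_N)_\fm$, the operator $u_N$ is an $R$-linear combination of products of at most $\dim Y$ homogeneous local operators of positive degree. The number of products can be bounded independently of $N$, because the $\OO$-submodules of $\End H^*(Y,\Lambda_N)_\fm$ need only boundedly many generators. Pass to a subsequence along which the degrees are constant and all coefficients and factors converge. Then $\lim u_N$ is an $R$-linear combination of products of limits of convergent sequences. So it acts on $H^*(Y,E)_x$ through $\wedge^*V$.
\end{proof}

\end{document}
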